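\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\nd}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Vinogradov's method on $\SL_2(\BZ)$]{Vinogradov's method on $\SL_2(\BZ)$ and exponential sums with shifted convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

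\begin{abstract}
We obtain a power saving in $\sum \lambda_1(n)\lambda_2(n+h)e(\alpha n^{\beta})$ for every non-integral $\beta>0$, and in the corresponding sum with $n^{it}$ once its length exceeds $|t|^{\varepsilon}$. Here $\lambda_1,\lambda_2$ are coefficients of Eisenstein series, such as the divisor function, or of newforms with complex multiplication by a field of odd class number. Polynomial phases of any degree are covered by a Weyl-type inequality for arbitrary polynomials on $\SL_2(\BZ)$. The proofs combine the Farey dissection with a version of Vinogradov's method for point sets that have no additive structure.
\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a holomorphic newform with normalized Fourier coefficients $\lambda_g(n)$, and write $e(x)=e^{2\pi i x}$. A basic question about the sum
\begin{equation}\label{eq: GL2 sum}
\sum_{N\leqslant n\leqslant 2N}\lambda_g(n)\,e(f(n)),\qquad f(x)=T\phi(x/N),
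\end{equation}
is how large $T$ may be before we lose the ability to show cancellation. Jutila \cite{Jut} saved a power of $N$ for $T<N^{3/2-\varepsilon}$ in level one, and Aggarwal, Holowinsky, Lin and Qi \cite{AHLQ} did so in any level by their Bessel $\delta$-method. For logarithmic and monomial phases, Holowinsky, Munshi and Qi \cite{HMQ} moved the exponent $3/2$ to $1.6365\ldots$. These arguments rest on summation formulae. The dual sums grow with $T$, so each argument stops at a fixed power of $N$.

There is no such barrier for $\GL_1$. The methods of Weyl, van der Corput and Vinogradov save a power of $N$ in $\sum e(f(n))$ for $T$ as large as $N^A$, whatever $A$ is. They also apply to \eqref{eq: GL2 sum} when $g$ is an Eisenstein series or has complex multiplication, since $\lambda_g(n)$ is then a sum over the values of a binary form.

In this paper we prove estimates of the same unrestricted kind for sums that are not reducible to $\GL_1$ in this way, namely the shifted convolution sums
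\begin{equation}\label{eq: S}
S_f(I)=\sum_{n\in I}\lambda_1(n)\lambda_2(n+h)\,e(f(n)).
\end{equation}
Here $h\geqslant 1$ is fixed and $I$ is any subinterval of $[N,2N]$. We call the pair $(\lambda_1,\lambda_2)$ \emph{admissible} in each of the following cases.
\begin{itemize}
\item[(E)] $\lambda_i(n)=\sum_{ab=n}\chi_i(a)\chi_i'(b)$ for Dirichlet characters $\chi_i,\chi_i'$.
\item[(C)] $\lambda_i(n)=\sum_{\mathrm{N}\mathfrak{a}=n}\psi_i(\mathfrak{a})$ are the normalized coefficients of the newforms attached to two Hecke characters $\psi_1,\psi_2$ of one imaginary quadratic field of odd class number. The weights, levels and nebentypus characters are arbitrary.
\end{itemize}
The trivial bound is $S_f(I)\ll N^{1+\varepsilon}$.

The model case is $d(n)d(n+h)$, which counts the solutions of $ad-bc=h$ with $bc=n$. About $N$ solutions have all four variables of size $\sqrt N$, and a line on the quadric contains only $O(1)$ of these. So there is no variable in which to apply Weyl differencing. The formula of Deshouillers and Iwaniec \cite{DI},
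\begin{equation}\label{eq: DI}
\sum_{n\leqslant x}d(n)d(n+h)=x\,p_h(\log x)+O(x^{2/3+\varepsilon}),\qquad \deg p_h=2,
\end{equation}
yields a power saving for $N^{\varepsilon}<T<N^{1/3-\varepsilon}$, and the spectral expansion of Motohashi \cite{Mot} allows larger $T$. See also \cite{HSZ} for the unshifted cuspidal sum. We know of no earlier power saving in \eqref{eq: S} for a logarithmic or fractional monomial phase with $T\geqslant N$.

\subsection*{Vinogradov's method without integrality}

The Farey dissection factors a typical matrix in $\SL_2(\BZ)$ as $\gamma_1\gamma_2$, and turns \eqref{eq: S} into a bilinear form. In suitable coordinates, each factor runs over a subset of a cube that is evenly spread down to a scale $N^{-c}$. The phase oscillates at the far finer scale $1/T$.

Two facts bridge this gap. First, on any evenly spread set, the polynomials of degree $k$ and size at most $N^A$ that have a large exponential sum fall into at most $N^B$ classes, where $B$ \emph{does not depend on $k$} (Lemma \ref{lem: large values}). Second, the matrix of mixed derivatives of our phase has large minors of every order $r$, and such a minor gains a factor $N^{c'r}$. Once $r$ is large in terms of $B$, the gain exceeds the loss. This gives a general bilinear estimate, Proposition \ref{prop: bilinear}.

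A polynomial phase has no such minors. In that case we use the self-similarity of $\SL_2(\BZ)$ to lower $B$ to $\varepsilon$ (Lemma \ref{lem: large values SL2}).

\subsection*{Main results}

\begin{thm}\label{thm: smooth}
Let $(\lambda_1,\lambda_2)$ be admissible and let $A\geqslant 1$. Let $\phi(x)=\log x$, or $\phi(x)=x^{\beta}$ with $\beta\in\BR\smallsetminus\{0,1,2,\dots\}$. There is $\delta=\delta(A,\phi)>0$ with the following property. If
\begin{equation}\label{eq: f}
f(x)=T\phi(x/N)+P(x),\qquad N^{1/A}\leqslant |T|\leqslant N^{A},
\end{equation}
with $T$ real and $P$ any real polynomial of degree at most $A$, then
\[
S_f(I)\ll N^{1-\delta}.
\]
The implied constant depends only on $\lambda_1,\lambda_2,h,\phi$ and $A$.
\end{thm}

\begin{thm}\label{thm: polynomial}
Let $(\lambda_1,\lambda_2)$ be admissible. For $k\geqslant1$ and $\varepsilon>0$ there is $\delta=\delta(k,\varepsilon)>0$ such that the following holds for all large $N$. For every real polynomial $P(x)=\alpha_kx^k+\dots+\alpha_1x$, either $|S_P(I)|\leqslant N^{1-\delta}$, or there is an integer $q$ with
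\begin{equation}\label{eq: major arc}
1\leqslant q\leqslant N^{\varepsilon},\qquad \|q\alpha_j\|\leqslant N^{\varepsilon-j}\quad (1\leqslant j\leqslant k).
\end{equation}
\end{thm}

Theorem \ref{thm: polynomial} comes from an inequality on the group itself. Call a monomial in the matrix entries $a,b,c,d$ \emph{reduced} if it is not divisible by $ad$. Every polynomial function on $\SL_2(\BR)$ is uniquely a sum $F=\sum F_{\bm}\bm$ over reduced monomials $\bm$. Let $|\gamma|$ be the largest absolute value of an entry of $\gamma$.

\begin{thm}\label{thm: SL2}
For $k\geqslant1$ and $\varepsilon>0$ there is $\delta>0$ such that the following holds for all large $X$. For every real polynomial $F$ of degree at most $k$, either
\[
\Big|\sum_{\gamma\in\SL_2(\BZ),\ |\gamma|\leqslant X}e(F(\gamma))\Big|\leqslant X^{2-\delta},
\]
or there is an integer $1\leqslant q\leqslant X^{\varepsilon}$ with $\|qF_{\bm}\|\leqslant X^{\varepsilon-\deg\bm}$ for all reduced $\bm\neq1$.
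\end{thm}

The closest relative of Theorem \ref{thm: SL2} that we know is the equidistribution theorem for random walks on tori of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, extended by He and de Saxc\'e \cite{HdS1,HdS2}. It gives a dichotomy of this shape when $\gamma$ is a random product with a fixed step distribution. The exponent there depends on that distribution, and the counting measure on a ball is not covered. Our proof is different and uses no sum-product theorem. Linear phases on $\SL_2(\BZ)$ are accessible to the $\delta$-method; see for instance \cite{SX}. The determinant equation with arbitrary weights on two adjacent entries is treated in \cite{DFI,BC,Pas}, but $e(f(bc))$ is not a weight of that form.

Several ingredients are borrowed. Factoring matrices in order to create bilinear forms is a device of Bourgain and Kontorovich \cite{BK}. The subdivision argument in \S\ref{sec: large values} and the use of high moments in both variables in \S\ref{sec: bilinear} go back to Vinogradov; see \cite[\S 8.5]{IK}. That his mean value theorem depends only on the spacing of the points is known from decoupling \cite{BDG,GZ}, and Lemma \ref{lem: large values} is a soft form of this fact.

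We stress two limitations. The exponents $\delta$ are very small, and we have not computed them. More seriously, the method does not reach cusp forms without complex multiplication. For those, a power saving in \eqref{eq: GL2 sum} or \eqref{eq: S} with $T$ an arbitrary power of $N$ remains open.

\subsection*{Examples}

Case (E) includes the divisor function and the number of representations as a sum of two squares. Case (C) includes $\lambda_1=\lambda_2=\lambda_g$ for the newform $g$ of any elliptic curve over $\BQ$ with complex multiplication. Summing Theorems \ref{thm: smooth} and \ref{thm: polynomial} over dyadic intervals gives the following.

\begin{cor}
Let $(\lambda_1,\lambda_2)$ be admissible, and let $\alpha\neq0$ and $\beta>0$ be real. If $\beta$ is an integer, assume that $\alpha$ is irrational and not a Liouville number. Then for some $\delta>0$,
\[
\sum_{n\leqslant N}\lambda_1(n)\lambda_2(n+h)\,e(\alpha n^{\beta})\ll N^{1-\delta}.
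\]
\end{cor}

\subsection*{Application: the additive divisor zeta function}

By \eqref{eq: DI}, the series
\[
D_h(s)=\sum_{n=1}^{\infty}\frac{d(n)d(n+h)}{n^{s}}
\]
continues to $\mathrm{Re}\,s>2/3$, with a single pole at $s=1$. Convexity bounds $D_h(\sigma+it)$ by $|t|^{C(1-\sigma)+\varepsilon}$ for a fixed $C>0$. We show that $C$ may be taken arbitrarily small near the line $\sigma=1$, as it may for the Riemann zeta function.

\begin{thm}\label{thm: zeta}
For every $\varepsilon>0$ there is $\delta>0$ such that
\[
D_h(\sigma+it)\ll_{h,\varepsilon}|t|^{\varepsilon(1-\sigma)}\log^3|t|\qquad(1-\delta\leqslant\sigma\leqslant1,\ |t|\geqslant2).
\]
\end{thm}

\subsection*{Notation}

We write $\|x\|$ for the distance from $x$ to $\BZ$. Put $\Gamma=\SL_2(\BZ)$ and $\Gamma_X=\{\gamma\in\Gamma:|\gamma|\leqslant X\}$, so that $\#\Gamma_X\asymp X^2$. The entries of $\gamma$ are $a,b,c,d$, and those of $\gamma_i$ are $a_i,b_i,c_i,d_i$. The statement $u=Y^{O(1)}$ means that $Y^{-C}\leqslant u\leqslant Y^{C}$ for a constant $C$. The parameters $N$, $X$ and $1/\kappa$ may be assumed large in terms of all fixed quantities.

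\section{The Farey dissection}

A matrix in $\SL_2(\BR)$ with $c>0$ is determined by $\xi=a/c$, $c$ and $x=d/c$. We denote it by
\[
[\xi,c,x]=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix}=\begin{pmatrix}c\xi&c\xi x-1/c\\c&cx\end{pmatrix}.
\]
With $v=x_1+\xi_2$, we have
\begin{equation}\label{eq: product}
[\xi_1,c_1,x_1][\xi_2,c_2,x_2]=\begin{pmatrix}1&\xi_1\\0&1\end{pmatrix}\begin{pmatrix}-c_2/c_1&0\\c_1c_2v&-c_1/c_2\end{pmatrix}\begin{pmatrix}1&x_2\\0&1\end{pmatrix}.
\end{equation}

\begin{lem}\label{lem: count}
Let $c\geqslant1$ be an integer, and let $J,J'$ be intervals of length $\sigma\leqslant1$. The number of $[\xi,c,x]\in\Gamma$ with $\xi\in J$ and $x\in J'$ is $O(\sigma^2c+c^{3/5})$.
\end{lem}

\begin{proof}
We are counting solutions of $ad\equiv1\ (\mathrm{mod}\ c)$ in a square of side $\sigma c$. By completion and Weil's bound for Kloosterman sums, their number is $\sigma^2\varphi(c)+O(c^{1/2+\varepsilon})$; see \cite{Shp}.
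\end{proof}

For an integer $K\geqslant1$, put
\[
\mathcal{F}_K=\{\gamma\in\Gamma:1\leqslant c,d\leqslant K<c+d\},\qquad\Gamma^+=\{\gamma\in\Gamma:a,c\geqslant1\}.
\]

\begin{lem}\label{lem: Farey}
Multiplication is a bijection from $\mathcal{F}_K\times\Gamma^+$ onto $\{\gamma\in\Gamma:c>K\}$. If $81\leqslant Z\leqslant K\leqslant X^{1/2}$, then all but $O(X^2Z^{-1/5})$ elements of $\Gamma_X$ have the form $\pm\gamma_1\gamma_2$, where $\gamma_1\in\mathcal{F}_K$, $\gamma_2\in\Gamma^+$ and
\begin{equation}\label{eq: regular}
|\gamma_i|\leqslant K_iZ,\qquad c_i\geqslant K_i/Z,\qquad K_1=K,\quad K_2=X/K.
\end{equation}
\end{lem}

\begin{proof}
The intervals $(b_1/d_1,a_1/c_1)$ with $\gamma_1\in\mathcal{F}_K$ are the gaps between consecutive Farey fractions of order $K$. If $c>K$, then $a/c$ lies in exactly one of them. The first column of $\gamma_2=\gamma_1^{-1}\gamma$ is
\begin{equation}\label{eq: column}
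a_2=c\,(d_1a/c-b_1),\qquad c_2=c\,(a_1-c_1a/c),
\end{equation}
and it is positive precisely for this $\gamma_1$. Conversely, if $a_2,c_2\geqslant1$ then $c=c_1a_2+d_1c_2>K$. This proves the first assertion.

Put $U=Z^{1/4}$. A first column $(a,c)$ belongs to $O(X/\max(|a|,|c|))$ elements of $\Gamma_X$. Hence $O(X^2U^{-1}\log U)$ elements have $|c|<X/U$, and we discard them. After a change of sign we have $c\geqslant X/U>K$.

Let $1\leqslant q\leqslant K$ and $\vartheta>0$. Since $c\nmid qa$, at most $2\vartheta c$ reduced classes $a\ (\mathrm{mod}\ c)$ satisfy $\|qa/c\|\leqslant\vartheta$. So this inequality holds for $O(\vartheta UX^2)$ of the remaining matrices. At a total cost of $O(X^2/U)$ matrices, we may therefore assume that
\[
\|qa/c\|>2/K\quad(q<K/U^2),\qquad\|qa/c\|>1/(KU^2)\quad(q\leqslant K).
\]
If $c_1<K/U^2$, then $d_1>K/2$ and $\|c_1a/c\|<1/d_1<2/K$, which has been excluded. Thus $c_1\geqslant K/U^2$, and likewise $d_1\geqslant K/U^2$. By \eqref{eq: column} and $c=c_1a_2+d_1c_2$, both $a_2$ and $c_2$ lie between $X/(KU^3)$ and $XU^2/K$. Finally $|a_1|,|b_1|\leqslant KU+1$, and the entries of
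\[
(b_2,d_2)=(d/c)(a_2,c_2)-(d_1,-c_1)/c
\]
are at most $XU^3/K+1$ in absolute value. This gives \eqref{eq: regular}.
\end{proof}

\section{Large values of polynomial exponential sums}\label{sec: large values}

\subsection{Basics of spaced measures}

Let $\CU=[0,1)^m$. All cubes are half-open, with sides parallel to the axes. For $0<\kappa\leqslant1$, we call a measure $\mu$ on $\CU$ \emph{$\kappa$-spaced} if $\mu(\CQ)\leqslant\vol\CQ$ for every cube $\CQ\subset\BR^m$ of side at least $\kappa$. If we restrict $\mu$ to a cube of side $\rho\geqslant\kappa$, divide by its volume, and dilate the cube to $\CU$, we obtain a $(\kappa/\rho)$-spaced measure.

Let $\mathcal{P}_k$ be the space of real polynomials in $m$ variables of degree at most $k$, modulo constants. For a cube $\CQ$ put
\[
\osc_{\CQ}\theta=\sup_{x,x'\in\CQ}|\theta(x)-\theta(x')|.
\]
This is a norm on $\mathcal{P}_k$. After $\CQ$ is dilated to $\CU$, it is equivalent to the size of the largest non-constant coefficient. In particular, if $\CQ'\subset\CQ$ has side $1/L$ times that of $\CQ$, then
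\begin{equation}\label{eq: growth}
\osc_{\CQ}\theta\ll L^k\osc_{\CQ'}\theta.
\end{equation}
A subset of $\mathcal{P}_k$ is \emph{separated on $\CQ$} if its elements are at mutual distance at least $1$ in this norm. Throughout this section $0<t\leqslant1/2$, the weight $\omega$ is a measurable function with $|\omega|\leqslant1$, and implied constants may depend on $m$ and $k$.

\begin{lem}\label{lem: low frequency}
There is $c_0=c_0(m,k)>0$ with the following property. Let $\mu$ be $\kappa$-spaced, and let $\Theta\subset\mathcal{P}_k$ be separated on $\CU$. Suppose that $\osc_{\CU}\theta\leqslant c_0t/\kappa$ and $|\int\omega\,e(\theta)\nd\mu|\geqslant t$ for all $\theta\in\Theta$. Then $\#\Theta\ll t^{-O(1)}$.
\end{lem}

\begin{proof}
This is the argument of Hal\'asz and Montgomery. Divide $\CU$ into congruent cubes $\CQ$ of side between $\kappa$ and $2\kappa$. Let $\omega_0$ be the function equal to $(\vol\CQ)^{-1}\int_{\CQ}\omega\nd\mu$ on each $\CQ$, so that $|\omega_0|\leqslant1$. Each $\theta\in\Theta$ varies by $O(c_0t)$ on $\CQ$. Hence $|\int_{\CU}\omega_0\,e(\theta)\nd x|\geqslant t/2$ if $c_0$ is small.

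Put $R=\#\Theta$. By the Cauchy inequality and Lemma \ref{lem: integral},
\[
(Rt/2)^2\leqslant\sum_{\theta,\theta'\in\Theta}\Big|\int_{\CU}e(\theta-\theta')\nd x\Big|\ll\sum_{\theta,\theta'\in\Theta}\big(1+\osc_{\CU}(\theta-\theta')\big)^{-1/k}.
\]
With $D=\dim\mathcal{P}_k$, the $j$-th nearest neighbour of $\theta$ is at distance $\gg j^{1/D}$. So the right-hand side is $O(R^{2-1/(2kD)})$, and the lemma follows.
\end{proof}

\subsection{Polynomials on spaced measures}

We now allow polynomials far larger than $1/\kappa$. It is essential that $B$ below is independent of the degree.

\begin{lem}\label{lem: large values}
Let $A\geqslant1$ be an integer and put $B=A(2A+1)^m$. Let $\mu$ be $\kappa$-spaced, and let $\Theta\subset\mathcal{P}_k$ be separated on $\CU$. Suppose that $\osc_{\CU}\theta\leqslant\kappa^{-A}$ and $|\int\omega\,e(\theta)\nd\mu|\geqslant t$ for all $\theta\in\Theta$. Then
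\[
\#\Theta\ll\kappa^{-B}t^{-O(1)},
\]
with implied constants depending on $m$, $k$ and $A$.
\end{lem}

\begin{proof}
Trivially $\#\Theta\ll\kappa^{-O(1)}$, so we may assume that $t\geqslant\kappa^{1/8}$. Put $L=\lfloor\kappa^{-1/(4k)}\rfloor$ and $t_i=2^{-i}t$. For $0\leqslant i\leqslant2k$ we construct a cube $\CQ_i$ of side $L^{-i}$ and a set $\Theta_i\subset\Theta$, separated on $\CQ_i$, such that
\[
\Big|\int_{\CQ_i}\omega\,e(\theta)\nd\mu\Big|\geqslant t_i\vol\CQ_i\quad(\theta\in\Theta_i),\qquad\#\Theta\ll t^{-O(1)}\#\Theta_i.
\]
We begin with $\CQ_0=\CU$ and $\Theta_0=\Theta$.

Divide $\CQ_i$ into $L^m$ congruent cubes $\CQ'$. The integral over $\CQ'$ is at most $\vol\CQ'$ in modulus. So for each $\theta\in\Theta_i$ it is at least $t_{i+1}\vol\CQ'$ for a proportion at least $t_{i+1}$ of the $\CQ'$. Hence one cube $\CQ_{i+1}$ has this property for all $\theta$ in a set $\Theta'\subset\Theta_i$ with $\#\Theta'\geqslant t_{i+1}\#\Theta_i$. Let $\Theta_{i+1}$ be a maximal subset of $\Theta'$ that is separated on $\CQ_{i+1}$.

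Fix $\theta_0\in\Theta_{i+1}$, and consider the $\theta\in\Theta'$ with $\osc_{\CQ_{i+1}}(\theta-\theta_0)<1$. By \eqref{eq: growth}, they satisfy $\osc_{\CQ_i}(\theta-\theta_0)\ll\kappa^{-1/4}$. The rescaled measure on $\CQ_i$ is $\kappa^{1/2}$-spaced. Lemma \ref{lem: low frequency}, with the weight $\omega\,e(\theta_0)$, shows that there are $\ll t^{-O(1)}$ such $\theta$. Thus $\#\Theta_i\ll t^{-O(1)}\#\Theta_{i+1}$, which completes the construction.

The cube $\CQ_{2k}$ has side $\asymp\kappa^{1/2}$. When it is dilated to $\CU$, the coefficients of degree $j$ of each $\theta\in\Theta$ become $O(\kappa^{j/2-A})$. Those with $j>2A$ are $O(\kappa^{1/2})$. There are at most $(2A+1)^m$ others, each of size $O(\kappa^{-A})$. Therefore $\#\Theta_{2k}\ll\kappa^{-B}$.
\end{proof}

\subsection{Polynomials on $\SL_2(\BZ)$}

The reduced monomials are a basis for the polynomial functions on $\SL_2(\BR)$, and also for those on the cone of singular matrices. Let $\mathcal{V}_k$ be the space of real polynomial functions on $\SL_2(\BR)$ of degree at most $k$, modulo constants. Let $\mathcal{V}_k(\BZ)$ be the lattice spanned by the reduced monomials. For $\theta=\sum\theta_{\bm}\bm$ and $X\geqslant1$, put
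\[
|\theta|_X=\max_{\bm\neq1}|\theta_{\bm}|X^{\deg\bm},\qquad\|\theta\|_X=\max_{\bm\neq1}\|\theta_{\bm}\|X^{\deg\bm}.
\]
The second of these defines a metric on the torus $\mathcal{V}_k/\mathcal{V}_k(\BZ)$. For $g\in\Gamma$, write $\theta^g(\gamma)=\theta(g\gamma)$. The substitution $ad=bc+1$ has integer coefficients and does not raise degrees. So $\theta\mapsto\theta^g$ preserves $\mathcal{V}_k(\BZ)$, and
\begin{equation}\label{eq: translate}
|\theta^g|_X\ll|\theta|_{|g|X}.
\end{equation}

Let $\mathcal{N}(X,t)$ be the largest size of a set $\Theta\subset\mathcal{V}_k/\mathcal{V}_k(\BZ)$ whose elements are at mutual distance at least $1$ for $\|\cdot\|_X$ and which, for some weight $\omega$, satisfies
\[
\Big|\sum_{\gamma\in\Gamma_X}\omega(\gamma)e(\theta(\gamma))\Big|\geqslant tX^2\qquad(\theta\in\Theta).
\]

\begin{lem}\label{lem: large values SL2}
For every $\varepsilon>0$ we have $\mathcal{N}(X,t)\ll X^{\varepsilon}t^{-O(1)}$, with implied constants depending on $k$ and $\varepsilon$.
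\end{lem}

\begin{proof}
Trivially $\mathcal{N}(X,t)\ll X^{O(1)}$. This settles the range $t<X^{-c_1}$, where $c_1=c_1(k)>0$ is a small constant. In the remaining range, put
\[
K=\lfloor X^{1/(100k)}\rfloor,\qquad Z=C_1t^{-5},\qquad X'=XZ/K\leqslant X^{1-1/(200k)},
\]
with $C_1$ a large constant. We shall prove that, for some $t'\gg t^{21}$,
\begin{equ ation}
\end{equation}
```

That draft broke off before the end of the proof, so here is the complete paper in one piece.

```latex
\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CA}{\mathcal{A}}
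\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\nd}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Vinogradov's method on $\SL_2(\BZ)$]{Vinogradov's method on $\SL_2(\BZ)$ and exponential sums with shifted convolutions}

\begin{abstract}
We obtain a power saving in $\sum \lambda_1(n)\lambda_2(n+h)e(\alpha n^{\beta})$ for every non-integral $\beta>0$, and in the corresponding sum with $n^{it}$ once its length exceeds $|t|^{\varepsilon}$. Here $\lambda_1,\lambda_2$ are coefficients of Eisenstein series, such as the divisor function, or of newforms with complex multiplication by a field of odd class number. Polynomial phases of any degree are covered by a Weyl-type inequality for arbitrary polynomials on $\SL_2(\BZ)$. The proofs combine the Farey dissection with a version of Vinogradov's method for point sets that have no additive structure.
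\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a holomorphic newform with normalized Fourier coefficients $\lambda_g(n)$, and write $e(x)=e^{2\pi i x}$. A basic question about the sum
\begin{equation}\label{eq: GL2 sum}
\sum_{N\leqslant n\leqslant 2N}\lambda_g(n)\,e(f(n)),\qquad f(x)=T\phi(x/N),
\end{equation}
is how large $T$ may be before we lose the ability to show cancellation. Jutila \cite{Jut} saved a power of $N$ for $T$ up to $N^{3/2-\varepsilon}$ in level one, and Aggarwal, Holowinsky, Lin and Qi \cite{AHLQ} did so in any level by their Bessel $\delta$-method. For logarithmic and monomial phases, Holowinsky, Munshi and Qi \cite{HMQ} moved the exponent $3/2$ to $1.6365\ldots$. These arguments rest on summation formulae. The dual sums grow with $T$, so each argument stops at a fixed power of $N$.

There is no such barrier for $\GL_1$. The methods of Weyl, van der Corput and Vinogradov save a power of $N$ in $\sum e(f(n))$ for $T$ as large as $N^A$, whatever $A$ is. They also apply to \eqref{eq: GL2 sum} when $g$ is an Eisenstein series or has complex multiplication, since $\lambda_g(n)$ is then a sum over representations by a binary form.

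In this paper we prove estimates of the same unrestricted kind for sums that do not reduce to $\GL_1$ in this way, namely the shifted convolution sums
\begin{equation}\label{eq: S}
S_f(I)=\sum_{n\in I}\lambda_1(n)\lambda_2(n+h)\,e(f(n)).
\end{equation}
Here $h\geqslant 1$ is fixed and $I$ is any subinterval of $[N,2N]$. We call the pair $(\lambda_1,\lambda_2)$ \emph{admissible} in each of the following cases.
\begin{itemize}
\item[(E)] $\lambda_i(n)=\sum_{ab=n}\chi_i(a)\chi_i'(b)$ for Dirichlet characters $\chi_i,\chi_i'$.
\item[(C)] $\lambda_i(n)=\sum_{\mathrm{N}\mathfrak{a}=n}\psi_i(\mathfrak{a})$ are the normalized coefficients of the newforms attached to two Hecke characters $\psi_1,\psi_2$ of one imaginary quadratic field of odd class number. The weights, levels and nebentypus characters are arbitrary.
\end{itemize}
The trivial bound is $S_f(I)\ll N^{1+\varepsilon}$.

The model case is $d(n)d(n+h)$, which counts the solutions of $ad-bc=h$ with $bc=n$. About $N$ solutions have all four variables of size $\sqrt N$, and a line on the quadric contains only $O(1)$ of these. So there is no variable in which to apply Weyl differencing. The formula of Deshouillers and Iwaniec \cite{DI} (see also \cite{Mot}),
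\begin{equation}\label{eq: DI}
\sum_{n\leqslant x}d(n)d(n+h)=x\,p_h(\log x)+O(x^{2/3+\varepsilon}),\qquad \deg p_h=2,
\end{equation}
yields a power saving for $N^{\varepsilon}<T<N^{1/3-\varepsilon}$, and the spectral expansion of Motohashi \cite{Mot} allows larger $T$. See \cite{HSZ} for the unshifted cuspidal sum. We know of no earlier power saving in \eqref{eq: S} for a logarithmic or fractional monomial phase with $T\geqslant N$.

\subsection*{Vinogradov's method without integrality}

The Farey dissection factors a typical matrix in $\SL_2(\BZ)$ as $\gamma_1\gamma_2$, and turns \eqref{eq: S} into a bilinear form. In suitable coordinates, each factor runs over a subset of a cube that is evenly spread down to a scale $N^{-c}$. The phase oscillates at the far finer scale $1/T$.

Two facts bridge this gap. First, on any evenly spread set, the polynomials of degree $k$ and size at most $N^A$ that have a large exponential sum fall into at most $N^B$ classes, where $B$ \emph{does not depend on $k$} (Lemma \ref{lem: large values}). Second, the matrix of mixed derivatives of our phase has large minors of every order $r$, and such a minor gains a factor $N^{c'r}$. Once $r$ is large in terms of $B$, the gain exceeds the loss. This gives a general bilinear estimate, Proposition \ref{prop: bilinear}.

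A polynomial phase has no such minors. In that case we use the self-similarity of $\SL_2(\BZ)$ to lower $B$ to $\varepsilon$ (Lemma \ref{lem: large values SL2}).

\subsection*{Main results}

\begin{thm}\label{thm: smooth}
Let $(\lambda_1,\lambda_2)$ be admissible and let $A\geqslant 1$. Let $\phi(x)=\log x$, or $\phi(x)=x^{\beta}$ with $\beta\in\BR\smallsetminus\{0,1,2,\dots\}$. There is $\delta=\delta(A,\phi)>0$ with the following property. If
\begin{equation}\label{eq: f}
f(x)=T\phi(x/N)+P(x),\qquad N^{1/A}\leqslant |T|\leqslant N^{A},
\end{equation}
with $T$ real and $P$ any real polynomial of degree at most $A$, then
\[
S_f(I)\ll N^{1-\delta}.
\]
The implied constant depends only on $\lambda_1,\lambda_2,h,\phi$ and $A$.
\end{thm}

\begin{thm}\label{thm: polynomial}
Let $(\lambda_1,\lambda_2)$ be admissible. For $k\geqslant1$ and $\varepsilon>0$ there is $\delta=\delta(k,\varepsilon)>0$ such that the following holds for all large $N$. For every real polynomial $P(x)=\alpha_kx^k+\dots+\alpha_1x$, either $|S_P(I)|\leqslant N^{1-\delta}$, or there is an integer $q$ with
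\begin{equation}\label{eq: major arc}
1\leqslant q\leqslant N^{\varepsilon},\qquad \|q\alpha_j\|\leqslant N^{\varepsilon-j}\quad (1\leqslant j\leqslant k).
\end{equation}
\end{thm}

Theorem \ref{thm: polynomial} comes from an inequality on the group itself. Call a monomial in the matrix entries $a,b,c,d$ \emph{reduced} if it is not divisible by $ad$. Every polynomial function on $\SL_2(\BR)$ is uniquely a sum $F=\sum F_{\bm}\bm$ over reduced monomials $\bm$. Let $|\gamma|$ be the largest absolute value of an entry of $\gamma$.

\begin{thm}\label{thm: SL2}
For $k\geqslant1$ and $\varepsilon>0$ there is $\delta>0$ such that the following holds for all large $X$. For every real polynomial $F$ of degree at most $k$, either
\[
\Big|\sum_{\gamma\in\SL_2(\BZ),\ |\gamma|\leqslant X}e(F(\gamma))\Big|\leqslant X^{2-\delta},
\]
or there is an integer $1\leqslant q\leqslant X^{\varepsilon}$ with $\|qF_{\bm}\|\leqslant X^{\varepsilon-\deg\bm}$ for all reduced $\bm\neq1$.
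\end{thm}

The closest relative of Theorem \ref{thm: SL2} that we know is the equidistribution theorem for random walks on tori of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, extended by He and de Saxc\'e \cite{HdS1,HdS2}. It gives a dichotomy of this shape when $\gamma$ is a random product with a fixed step distribution. The exponent there depends on that distribution, and the counting measure on a ball is not covered. Our proof is different and uses no sum-product theorem. Linear phases on $\SL_2(\BZ)$ are accessible to the $\delta$-method; see for instance \cite{SX}. The determinant equation with arbitrary weights on two adjacent entries is treated in \cite{DFI,BC,Pas}, but $e(f(bc))$ is not a weight of that form.

Several ingredients are borrowed. Factoring matrices in order to create bilinear forms is a device of Bourgain and Kontorovich \cite{BK}. The subdivision argument in \S\ref{sec: large values} and the use of high moments in both variables in \S\ref{sec: bilinear} go back to Vinogradov; see \cite[\S 8.5]{IK}. That his mean value theorem depends only on the spacing of the points is known from decoupling \cite{BDG,GZ}, and Lemma \ref{lem: large values} is a soft form of this fact.

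We stress two limitations. The exponents $\delta$ are very small, and we have not computed them. More seriously, the method does not reach cusp forms without complex multiplication. For those, a power saving in \eqref{eq: GL2 sum} or \eqref{eq: S} with $T$ an arbitrary power of $N$ remains open in general.

\subsection*{Examples}

Case (E) includes the divisor function and the number of representations as a sum of two squares. Case (C) includes $\lambda_1=\lambda_2=\lambda_g$ for the newform $g$ of any elliptic curve over $\BQ$ with complex multiplication. Summing Theorems \ref{thm: smooth} and \ref{thm: polynomial} over dyadic intervals gives the following.

\begin{cor}
Let $(\lambda_1,\lambda_2)$ be admissible, and let $\alpha\neq0$ and $\beta>0$ be real. If $\beta$ is an integer, assume that $\alpha$ is irrational and not a Liouville number. Then for some $\delta>0$,
\[
\sum_{n\leqslant N}\lambda_1(n)\lambda_2(n+h)\,e(\alpha n^{\beta})\ll N^{1-\delta}.
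\]
\end{cor}

\subsection*{Application: the additive divisor zeta function}

By \eqref{eq: DI}, the series
\[
D_h(s)=\sum_{n=1}^{\infty}\frac{d(n)d(n+h)}{n^{s}}
\]
continues to $\mathrm{Re}\,s>2/3$, with a single pole at $s=1$. Convexity bounds $D_h(\sigma+it)$ by $|t|^{C(1-\sigma)+\varepsilon}$ for a fixed $C>0$. We show that $C$ may be taken arbitrarily small near the line $\sigma=1$, as it may for the Riemann zeta function.

\begin{thm}\label{thm: zeta}
For every $\varepsilon>0$ there is $\delta>0$ such that
\[
D_h(\sigma+it)\ll_{h,\varepsilon}|t|^{\varepsilon(1-\sigma)}\log^3|t|\qquad(1-\delta\leqslant\sigma\leqslant1,\ |t|\geqslant2).
\]
\end{thm}

\subsection*{Notation}

We write $\|x\|$ for the distance from $x$ to $\BZ$. Put $\Gamma=\SL_2(\BZ)$ and $\Gamma_X=\{\gamma\in\Gamma:|\gamma|\leqslant X\}$, so that $\#\Gamma_X\asymp X^2$. The entries of $\gamma$ are $a,b,c,d$, and those of $\gamma_i$ are $a_i,b_i,c_i,d_i$. The statement $u=Y^{O(1)}$ means that $Y^{-C}\leqslant u\leqslant Y^{C}$ for a constant $C$. The parameters $N$, $X$ and $1/\kappa$ may be assumed large in terms of all fixed quantities.

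\section{The Farey dissection}

A matrix in $\SL_2(\BR)$ with $c>0$ is determined by $\xi=a/c$, $c$ and $x=d/c$. We denote it by
\[
[\xi,c,x]=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix}=\begin{pmatrix}c\xi&c\xi x-1/c\\c&cx\end{pmatrix}.
\]
With $v=x_1+\xi_2$, we have
\begin{equation}\label{eq: product}
[\xi_1,c_1,x_1][\xi_2,c_2,x_2]=\begin{pmatrix}1&\xi_1\\0&1\end{pmatrix}\begin{pmatrix}-c_2/c_1&0\\c_1c_2v&-c_1/c_2\end{pmatrix}\begin{pmatrix}1&x_2\\0&1\end{pmatrix}.
\end{equation}

\begin{lem}\label{lem: count}
Let $c\geqslant1$ be an integer, and let $J,J'$ be intervals of length $\sigma\leqslant1$. The number of $[\xi,c,x]\in\Gamma$ with $\xi\in J$ and $x\in J'$ is $O(\sigma^2c+c^{3/5})$.
\end{lem}

\begin{proof}
We are counting solutions of $ad\equiv1\ (\mathrm{mod}\ c)$ in a square of side $\sigma c$. By completion and Weil's bound for Kloosterman sums, their number is $\sigma^2\varphi(c)+O(c^{1/2+\varepsilon})$; see \cite{Shp}.
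\end{proof}

For an integer $K\geqslant1$, put
\[
\mathcal{F}_K=\{\gamma\in\Gamma:1\leqslant c,d\leqslant K<c+d\},\qquad\Gamma^+=\{\gamma\in\Gamma:a,c\geqslant1\}.
\]

\begin{lem}\label{lem: Farey}
Multiplication is a bijection from $\mathcal{F}_K\times\Gamma^+$ onto $\{\gamma\in\Gamma:c>K\}$. If $81\leqslant Z\leqslant K\leqslant X^{1/2}$, then all but $O(X^2Z^{-1/5})$ elements of $\Gamma_X$ have the form $\pm\gamma_1\gamma_2$, where $\gamma_1\in\mathcal{F}_K$, $\gamma_2\in\Gamma^+$ and
\begin{equation}\label{eq: regular}
|\gamma_i|\leqslant K_iZ,\qquad c_i\geqslant K_i/Z,\qquad K_1=K,\quad K_2=X/K.
\end{equation}
\end{lem}

\begin{proof}
The intervals $(b_1/d_1,a_1/c_1)$ with $\gamma_1\in\mathcal{F}_K$ are the gaps between consecutive Farey fractions of order $K$. If $c>K$, then $a/c$ lies in exactly one of them. The first column of $\gamma_2=\gamma_1^{-1}\gamma$ is
\begin{equation}\label{eq: column}
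a_2=c\,(d_1a/c-b_1),\qquad c_2=c\,(a_1-c_1a/c),
\end{equation}
and it is positive precisely for this $\gamma_1$. Conversely, if $a_2,c_2\geqslant1$ then $c=c_1a_2+d_1c_2>K$. This proves the first assertion.

Put $U=Z^{1/4}$. A first column $(a,c)$ belongs to $O(X/\max(|a|,|c|))$ elements of $\Gamma_X$. Hence $O(X^2U^{-1}\log U)$ elements have $|c|<X/U$, and we discard them. After a change of sign we have $c\geqslant X/U>K$.

Let $1\leqslant q\leqslant K$ and $\vartheta>0$. Since $c\nmid qa$, at most $2\vartheta c$ reduced classes $a\ (\mathrm{mod}\ c)$ satisfy $\|qa/c\|\leqslant\vartheta$. So this inequality holds for $O(\vartheta UX^2)$ of the remaining matrices. At a total cost of $O(X^2/U)$ matrices, we may therefore assume that
\[
\|qa/c\|>2/K\quad(q<K/U^2),\qquad\|qa/c\|>1/(KU^2)\quad(q\leqslant K).
\]
If $c_1<K/U^2$, then $d_1>K/2$ and $\|c_1a/c\|<1/d_1<2/K$, which has been excluded. Thus $c_1\geqslant K/U^2$, and likewise $d_1\geqslant K/U^2$. By \eqref{eq: column} and $c=c_1a_2+d_1c_2$, both $a_2$ and $c_2$ lie between $X/(KU^3)$ and $XU^2/K$. Finally $|a_1|,|b_1|\leqslant KU+1$, and the entries of
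\[
(b_2,d_2)=(d/c)(a_2,c_2)-(d_1,-c_1)/c
\]
are at most $XU^3/K+1$ in absolute value. This gives \eqref{eq: regular}.
\end{proof}

\section{Large values of polynomial exponential sums}\label{sec: large values}

\subsection{Basics of spaced measures}

Let $\CU=[0,1)^m$. All cubes are half-open, with sides parallel to the axes. For $0<\kappa\leqslant1$, we call a measure $\mu$ on $\CU$ \emph{$\kappa$-spaced} if $\mu(\CQ)\leqslant\vol\CQ$ for every cube $\CQ\subset\BR^m$ of side at least $\kappa$. If we restrict $\mu$ to a cube of side $\rho\geqslant\kappa$, divide by its volume, and dilate the cube to $\CU$, we obtain a $(\kappa/\rho)$-spaced measure.

Let $\mathcal{P}_k$ be the space of real polynomials in $m$ variables of degree at most $k$, modulo constants. For a cube $\CQ$ put
\[
\osc_{\CQ}\theta=\sup_{x,x'\in\CQ}|\theta(x)-\theta(x')|.
\]
This is a norm on $\mathcal{P}_k$. After $\CQ$ is dilated to $\CU$, it is equivalent to the size of the largest non-constant coefficient. In particular, if $\CQ'\subset\CQ$ has side $1/L$ times that of $\CQ$, then
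\begin{equation}\label{eq: growth}
\osc_{\CQ}\theta\ll L^k\osc_{\CQ'}\theta.
\end{equation}
A subset of $\mathcal{P}_k$ is \emph{separated on $\CQ$} if its elements are at mutual distance at least $1$ in this norm. Throughout this section $0<t\leqslant1/2$, the weight $\omega$ is a measurable function with $|\omega|\leqslant1$, and implied constants may depend on $m$ and $k$.

\begin{lem}\label{lem: low frequency}
There is $c_0=c_0(m,k)>0$ with the following property. Let $\mu$ be $\kappa$-spaced, and let $\Theta\subset\mathcal{P}_k$ be separated on $\CU$. Suppose that $\osc_{\CU}\theta\leqslant c_0t/\kappa$ and $|\int\omega\,e(\theta)\nd\mu|\geqslant t$ for all $\theta\in\Theta$. Then $\#\Theta\ll t^{-O(1)}$.
\end{lem}

\begin{proof}
This is the argument of Hal\'asz and Montgomery. Divide $\CU$ into congruent cubes $\CQ$ of side between $\kappa$ and $2\kappa$. Let $\omega_0$ be the function equal to $(\vol\CQ)^{-1}\int_{\CQ}\omega\nd\mu$ on each $\CQ$, so that $|\omega_0|\leqslant1$. Each $\theta\in\Theta$ varies by $O(c_0t)$ on $\CQ$. Hence $|\int_{\CU}\omega_0\,e(\theta)\nd x|\geqslant t/2$ if $c_0$ is small.

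Put $R=\#\Theta$. By the Cauchy inequality and Lemma \ref{lem: integral},
\[
(Rt/2)^2\leqslant\sum_{\theta,\theta'\in\Theta}\Big|\int_{\CU}e(\theta-\theta')\nd x\Big|\ll\sum_{\theta,\theta'\in\Theta}\big(1+\osc_{\CU}(\theta-\theta')\big)^{-1/k}.
\]
With $D=\dim\mathcal{P}_k$, the $j$-th nearest neighbour of $\theta$ is at distance $\gg j^{1/D}$. So the right-hand side is $O(R^{2-1/(2kD)})$, and the lemma follows.
\end{proof}

\subsection{Polynomials on spaced measures}

We now allow polynomials far larger than $1/\kappa$. It is essential that $B$ below is independent of the degree.

\begin{lem}\label{lem: large values}
Let $A\geqslant1$ be an integer and put $B=A(2A+1)^m$. Let $\mu$ be $\kappa$-spaced, and let $\Theta\subset\mathcal{P}_k$ be separated on $\CU$. Suppose that $\osc_{\CU}\theta\leqslant\kappa^{-A}$ and $|\int\omega\,e(\theta)\nd\mu|\geqslant t$ for all $\theta\in\Theta$. Then
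\[
\#\Theta\ll\kappa^{-B}t^{-O(1)},
\]
with implied constants depending on $m$, $k$ and $A$.
\end{lem}

\begin{proof}
Trivially $\#\Theta\ll\kappa^{-O(1)}$, so we may assume that $t\geqslant\kappa^{1/8}$. Put $L=\lfloor\kappa^{-1/(4k)}\rfloor$ and $t_i=2^{-i}t$. For $0\leqslant i\leqslant2k$ we construct a cube $\CQ_i$ of side $L^{-i}$ and a set $\Theta_i\subset\Theta$, separated on $\CQ_i$, such that
\[
\Big|\int_{\CQ_i}\omega\,e(\theta)\nd\mu\Big|\geqslant t_i\vol\CQ_i\quad(\theta\in\Theta_i),\qquad\#\Theta\ll t^{-O(1)}\#\Theta_i.
\]
We begin with $\CQ_0=\CU$ and $\Theta_0=\Theta$.

Divide $\CQ_i$ into $L^m$ congruent cubes $\CQ'$. The integral over $\CQ'$ is at most $\vol\CQ'$ in modulus. So for each $\theta\in\Theta_i$, its modulus is at least $t_{i+1}\vol\CQ'$ for a proportion at least $t_{i+1}$ of the $\CQ'$. Hence one cube $\CQ_{i+1}$ has this property for all $\theta$ in a set $\Theta'\subset\Theta_i$ with $\#\Theta'\geqslant t_{i+1}\#\Theta_i$. Let $\Theta_{i+1}$ be a maximal subset of $\Theta'$ that is separated on $\CQ_{i+1}$.

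Fix $\theta_0\in\Theta_{i+1}$, and consider the $\theta\in\Theta'$ with $\osc_{\CQ_{i+1}}(\theta-\theta_0)<1$. By \eqref{eq: growth}, they satisfy $\osc_{\CQ_i}(\theta-\theta_0)\ll\kappa^{-1/4}$. The rescaled measure on $\CQ_i$ is $\kappa^{1/2}$-spaced. Lemma \ref{lem: low frequency}, with the weight $\omega\,e(\theta_0)$, shows that there are $\ll t^{-O(1)}$ such $\theta$. Thus $\#\Theta_i\ll t^{-O(1)}\#\Theta_{i+1}$, which completes the construction.

The cube $\CQ_{2k}$ has side $\asymp\kappa^{1/2}$. When it is dilated to $\CU$, the coefficients of degree $j$ of each $\theta\in\Theta$ become $O(\kappa^{j/2-A})$. Those with $j>2A$ are $O(\kappa^{1/2})$. There are at most $(2A+1)^m$ others, each of size $O(\kappa^{-A})$. Therefore $\#\Theta_{2k}\ll\kappa^{-B}$.
\end{proof}

\subsection{Polynomials on $\SL_2(\BZ)$}

The reduced monomials are a basis for the polynomial functions on $\SL_2(\BR)$, and also for those on the cone of singular matrices. Let $\mathcal{V}_k$ be the space of real polynomial functions on $\SL_2(\BR)$ of degree at most $k$, modulo constants. Let $\mathcal{V}_k(\BZ)$ be the lattice spanned by the reduced monomials. For $\theta=\sum\theta_{\bm}\bm$ and $X\geqslant1$, put
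\[
|\theta|_X=\max_{\bm\neq1}|\theta_{\bm}|X^{\deg\bm},\qquad\|\theta\|_X=\max_{\bm\neq1}\|\theta_{\bm}\|X^{\deg\bm}.
\]
The second of these defines a metric on the torus $\mathcal{V}_k/\mathcal{V}_k(\BZ)$. For $g\in\Gamma$, write $\theta^g(\gamma)=\theta(g\gamma)$. The substitution $ad=bc+1$ has integer coefficients and does not raise degrees. So $\theta\mapsto\theta^g$ preserves $\mathcal{V}_k(\BZ)$, and
\begin{equation}\label{eq: translate}
|\theta^g|_X\ll|\theta|_{|g|X}.
\end{equation}

Let $\mathcal{N}(X,t)$ be the largest size of a set $\Theta\subset\mathcal{V}_k/\mathcal{V}_k(\BZ)$ whose elements are at mutual distance at least $1$ for $\|\cdot\|_X$ and which, for some weight $\omega$, satisfies
\[
\Big|\sum_{\gamma\in\Gamma_X}\omega(\gamma)e(\theta(\gamma))\Big|\geqslant tX^2\qquad(\theta\in\Theta).
\]

\begin{lem}\label{lem: large values SL2}
For every $\varepsilon>0$ we have $\mathcal{N}(X,t)\ll X^{\varepsilon}t^{-O(1)}$, with implied constants depending on $k$ and $\varepsilon$.
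\end{lem}

\begin{proof}
Trivially $\mathcal{N}(X,t)\ll X^{O(1)}$. This settles the range $t<X^{-1/(2000k)}$. In the remaining range, put
\[
K=\lfloor X^{1/(100k)}\rfloor,\qquad Z=C_1t^{-5},\qquad X'=XZ/K\leqslant X^{1-1/(200k)},
\]
with $C_1$ a large constant. We shall prove that, for some $t'\gg t^{21}$,
\begin{equation}\label{eq: recursion}
\mathcal{N}(X,t)\ll t^{-O(1)}\mathcal{N}(X',t').
\end{equation}
A bound $\mathcal{N}(X,t)\ll X^{E}t^{-O(1)}$ then implies the same bound with $E$ multiplied by $1-1/(200k)$, and the lemma follows after finitely many steps.

Let $\Theta$ and $\omega$ be as in the definition of $\mathcal{N}(X,t)$. By Lemma \ref{lem: Farey}, after removing at most $tX^2/2$ elements we may write $\Gamma_X$ as a disjoint union of sets $g\mathcal{S}_g$, with $g\in\Gamma_{KZ}$ and $\mathcal{S}_g\subset\Gamma_{X'}$. Note that $(KZ)^2X'^2=Z^4X^2$. So there is $t'\asymp tZ^{-4}$ such that each $\theta\in\Theta$ satisfies
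\[
\Big|\sum_{\gamma\in\mathcal{S}_g}\omega(g\gamma)e(\theta^g(\gamma))\Big|\geqslant t'X'^2
\]
for a proportion $\gg t'$ of the $g\in\Gamma_{KZ}$. Fix one $g$ for which this holds for a proportion $\gg t'$ of the $\theta\in\Theta$. The corresponding $\theta^g$ are covered by $\mathcal{N}(X',t')$ balls of radius $1$ for $\|\cdot\|_{X'}$. It remains to show that each ball accounts for $\ll t^{-O(1)}$ of them.

Let $\theta_0^g$ and $\theta^g$ lie in the same ball, with $\theta_0$ fixed. Choose representatives in $\mathcal{V}_k$ with $|\theta^g-\theta_0^g|_{X'}\leqslant2$. Applying \eqref{eq: translate} to $g^{-1}$, we find that
\begin{equation}\label{eq: small difference}
|\theta-\theta_0|_X\ll(KZX/X')^k=K^{2k}\leqslant X^{1/50}.
\end{equation}
Split $\Gamma_X$ into eight parts, according to the position and sign of an entry of largest modulus. For at least an eighth of these $\theta$, the sum over one and the same part has modulus at least $tX^2/8$. We treat the part $c=|\gamma|$; the others differ only by a permutation of the entries and by signs.

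With $y=c/X$, we have
\[
\frac{\gamma}{X}=y\begin{pmatrix}\xi&\xi x\\1&x\end{pmatrix}+O\Big(\frac1X\Big),\qquad(\xi,y,x)\in\CQ=[-1,2)^3.
\]
Hence $(\theta-\theta_0)(\gamma)=\theta^*(\xi,y,x)+O(X^{-1/2})$, where
\[
\theta^*(\xi,y,x)=\sum_{\bm}(\theta-\theta_0)_{\bm}X^{\deg\bm}\,\bm(y\xi,y\xi x,y,yx).
\]
The reduced monomials are linearly independent on the singular matrices. So the linear map $\theta-\theta_0\mapsto\theta^*$ carries $|\cdot|_X$ to a norm equivalent to $\osc_{\CQ}$, uniformly in $X$. In particular, a positive proportion of the $\theta^*$ are separated on $\CQ$. By Lemma \ref{lem: count}, a fixed multiple of $X^{-2}$ times the counting measure on the points $(\xi,y,x)$ becomes $X^{-1/5}$-spaced when $\CQ$ is dilated to $\CU$. In view of \eqref{eq: small difference}, Lemma \ref{lem: low frequency} applies with the weight $\omega\,e(\theta_0)$, and gives \eqref{eq: recursion}.
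\end{proof}

\section{Two bilinear estimates}\label{sec: bilinear}

\subsection{Phases with large minors}

\begin{prop}\label{prop: bilinear}
For integers $m,A\geqslant1$ there is an integer $r=r(m,A)$ with the following property. For every integer $\ell\geqslant1$ there are $k$ and $\delta>0$, depending on $m,A,\ell$, such that
\[
\iint\omega_1(x)\omega_2(y)\,e(\Phi(x,y))\nd\mu_1(x)\nd\mu_2(y)\ll_{m,A,\ell}\kappa^{\delta}
\]
whenever $|\omega_1|,|\omega_2|\leqslant1$, the measures $\mu_1,\mu_2$ are $\kappa$-spaced, and $\Phi$ is a smooth real function on $\CU\times\CU$ satisfying the following two conditions.
\begin{itemize}
\item[(1)] Its partial derivatives of order at most $k$ are bounded by $\kappa^{-A}$.
\item[(2)] $\big|\det\big(\partial_{x_1}^i\partial_{y_1}^j\Phi\big)_{\ell\leqslant i,j<\ell+r}\big|\geqslant\kappa^{-r/A}$ everywhere.
\end{itemize}
\end{prop}

\begin{proof}
Let $B$ be the exponent of Lemma \ref{lem: large values} with $2A+2$ in place of $A$. Put
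\[
r=2A(2B+1),\qquad\vartheta=\frac1{4A(\ell+r)},\qquad k=\frac{A+1}{\vartheta}.
\]
Divide both copies of $\CU$ into cubes of side $\rho=1/\lceil\kappa^{-\vartheta}\rceil$. On a pair of such cubes, $\Phi$ differs from its Taylor polynomial of degree $k-1$ by $O(\kappa^{-A}\rho^k)=O(\kappa)$. We dilate the two cubes to $\CU$ and normalize the measures. It then suffices to bound the same integral $\mathcal{I}$ when $\mu_1,\mu_2$ are $\kappa^{1/2}$-spaced and $\Phi$ is a polynomial of degree less than $k$ with coefficients $O(\kappa^{-A})$. Moreover, the matrix $\Delta$ of coefficients of $x_1^iy_1^j$, for $\ell\leqslant i,j<\ell+r$, satisfies
\begin{equation}\label{eq: det}
|\det\Delta|\gg\rho^{2r(\ell+r)}\kappa^{-r/A}\gg\kappa^{-r/(2A)}=\kappa^{-2B-1}.
\end{equation}

By Lemma \ref{lem: large values}, there is $0<\tau<1$ such that the following holds with $t=\kappa^{\tau}$ and $i=1,2$.
\begin{itemize}
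\item[$(*)$] The $\theta\in\mathcal{P}_k$ with $\osc_{\CU}\theta\leqslant\kappa^{-A-1}$ and $|\int e(\theta)\nd\mu_i|\geqslant t$ are covered by $O(\kappa^{-B})$ balls of radius $1$.
\end{itemize}
Choose an integer $p$ with $2p\tau\geqslant B+1$. For $\mathbf{y}=(y^{(1)},\dots,y^{(2p)})$ and any function $G$ of $y$, write
\begin{equation}\label{eq: alternating}
G[\mathbf{y}]=\sum_{j=1}^{p}\big(G(y^{(j)})-G(y^{(p+j)})\big).
\end{equation}
Put $\theta_{\mathbf{y}}(x)=\Phi(x,\cdot)[\mathbf{y}]$. By H\"older's inequality,
\begin{equation}\label{eq: Holder}
|\mathcal{I}|^{2p}\leqslant\int\Big|\int e(\theta_{\mathbf{y}})\nd\mu_1\Big|\nd\mu_2^{\otimes2p}(\mathbf{y}).
\end{equation}

Let $G(y)\in\BR^r$ be the vector of coefficients of $x_1^{\ell},\dots,x_1^{\ell+r-1}$ in $\Phi(\cdot,y)$. If $\theta_{\mathbf{y}}$ lies in a given ball of radius $1$, then $G[\mathbf{y}]$ lies in a given cube of bounded side. The indicator function of that cube has a majorant whose Fourier transform is bounded and supported in $[-1,1]^r$. So \eqref{eq: Holder} and $(*)$ for $\mu_1$ give
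\[
|\mathcal{I}|^{2p}\ll t+\kappa^{-B}\int_{[-1,1]^r}\Big|\int e(u\cdot G)\nd\mu_2\Big|^{2p}\nd u.
\]
By $(*)$ for $\mu_2$, the inner integral is less than $t$ in modulus unless the polynomial $u\cdot G$ lies in one of $O(\kappa^{-B})$ balls of radius $1$. Its coefficients at $y_1^{\ell},\dots,y_1^{\ell+r-1}$ form the vector $u\Delta$. So each ball confines $u$ to a set of measure $O(1/|\det\Delta|)$. By \eqref{eq: det},
\[
|\mathcal{I}|^{2p}\ll t+\kappa^{-B}\big(t^{2p}+\kappa^{-B}\kappa^{2B+1}\big)\ll\kappa^{\tau}.
\]
We may take $\delta=\tau/(2p)$.
\end{proof}

\subsection{Polynomial phases}

\begin{prop}\label{prop: bilinear polynomial}
For $k\geqslant1$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $X_1\leqslant X_2\leqslant X_1^2$, with $X=X_1X_2$ large, and let $\CA_i\subset\Gamma_{X_i}$. If $F\in\mathcal{V}_k$ and
\[
\Big|\sum_{\gamma_1\in\CA_1}\sum_{\gamma_2\in\CA_2}e(F(\gamma_1\gamma_2))\Big|\geqslant X^{2-\delta},
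\]
then $\|qF\|_X\leqslant X^{\varepsilon}$ for some integer $1\leqslant q\leqslant X^{\varepsilon}$.
\end{prop}

\begin{proof}
Expand $F(g_1g_2)=\sum\beta_{\bm,\bn}\,\bm(g_1)\bn(g_2)$ in reduced monomials. Fix $\bm,\bn\neq1$, let $G(g_2)$ be the coefficient of $\bm(g_1)$, and put $U=X_1^{\deg\bm}$. Let $\mu_i$ be $X_i^{-2}$ times the counting measure on $\CA_i$; it has bounded mass.

Let $\vartheta>0$ be small in terms of $k$ and $\varepsilon$. By Lemma \ref{lem: large values SL2}, there is $0<\tau<\vartheta$ such that $\mathcal{N}(X_i,t)\ll X^{\vartheta}$ for $t=X^{-\tau}$. Choose an integer $p$ with $2p\tau\geqslant3\vartheta$, and put $\delta=\tau/(4p)$.

We apply H\"older's inequality as in \eqref{eq: Holder}, with $\Phi(g_1,g_2)=F(g_1g_2)$. The $\theta_{\mathbf{y}}$ with $|\int e(\theta_{\mathbf{y}})\nd\mu_1|\geqslant t$ lie in $O(X^{\vartheta})$ balls of radius $1$ for $\|\cdot\|_{X_1}$. Each ball confines $G[\mathbf{y}]$ to an arc of length $2/U$ modulo $1$. Majorizing the arc by a Fej\'er kernel, we obtain
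\[
X^{-\tau/2}\ll t+\frac{X^{\vartheta}}{U}\sum_{|u|\leqslant U}\Big|\int e(uG)\nd\mu_2\Big|^{2p}.
\]
Hence $|\int e(uG)\nd\mu_2|\geqslant t$ for $\gg UX^{-2\vartheta}$ integers $|u|\leqslant U$. For $\gg UX^{-3\vartheta}$ of them, $uG$ lies in a single ball of radius $1$ for $\|\cdot\|_{X_2}$. Taking differences, we see that $\|u\beta_{\bm,\bn}\|\leqslant2X_2^{-\deg\bn}$ for $\gg UX^{-3\vartheta}$ positive integers $u\leqslant2U$. Apply Lemma \ref{lem: Weyl}\,(2), and multiply the resulting denominators over all pairs $\bm,\bn$. This gives $q\ll X^{O(\vartheta)}$ with
\begin{equation}\label{eq: beta}
\|q\beta_{\bm,\bn}\|\ll X^{O(\vartheta)-j}\qquad(\deg\bm=\deg\bn=j\geqslant1).
\end{equation}

Let $F_j$ be the part of $F$ spanned by the reduced monomials of degree $j$. The vector of the $\beta_{\bm,\bn}$ in \eqref{eq: beta} equals $\sum_{i\geqslant j}M_{ji}F_i$, for fixed integer matrices $M_{ji}$. The matrix $M_{jj}$ is injective. Indeed, $M_{jj}F_j$ is the reduced expansion of $F_j(g_1g_2)$ on pairs of \emph{singular} matrices, and every singular matrix is a product of two singular ones. So $M_{jj}$ has a rational left inverse. By descending induction on $j$, a bounded multiple $q'$ of $q$ satisfies $\|q'F\|_X\ll X^{O(\vartheta)}$. The proposition follows.
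\end{proof}

\section{Application of the Farey dissection and the bilinear estimates}

Let $Y=X^{\eta}$, with $\eta>0$ small. Let $\varrho$ be a bounded function on $\Gamma$ that depends only on the residue class of $\gamma$ to a fixed modulus. Let $w$ be a function on real $2\times2$ matrices with
\begin{equation}\label{eq: weight}
|w|\leqslant1,\qquad|w(g)-w(g')|\leqslant Y|g-g'|,\qquad w(g)=0\ \text{ if }|g|>Y.
\end{equation}
In this section we estimate
\[
\Sigma(F)=\sum_{\gamma\in\Gamma}\varrho(\gamma)\,w(\gamma/X)\,e(F(\gamma)).
\]

\subsection{Separation of variables}\label{sec: separation}

Put $Z=Y^{15}$, and let $K$ be an integer with $Z\leqslant K\leqslant X^{1/2}$. Apply Lemma \ref{lem: Farey} with $XY$ in place of $X$, so that $K_1=K$ and $K_2=XY/K$. With an error $O(X^2/Y)$, the sum $\Sigma(F)$ becomes a sum over $\gamma=\pm\gamma_1\gamma_2$, where $\gamma_1\in\mathcal{F}_K$ and $\gamma_2\in\Gamma^+$ vary \emph{independently} subject to \eqref{eq: regular}. There are $O(X^2Y^2Z^4)$ such pairs.

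Write $g_i=[\xi_i,K_iy_i,x_i]$. The conditions \eqref{eq: regular} imply $|\xi_i|,|x_i|\leqslant Z^2$ and $1/Z\leqslant y_i\leqslant Z$. Cover this range of $(\xi_i,y_i,x_i)$ by disjoint cubes $\mathcal{B}_i$ of side $1/W$, where $W=Z^{C_0}$ for a large absolute constant $C_0$. By \eqref{eq: product}, the entries of $g_1g_2/X$ are polynomials of bounded degree in $\xi_i,x_i,y_i,1/y_i$ with coefficients $O(Y)$. Hence, when $\mathcal{B}_1$ and $\mathcal{B}_2$ are dilated to $\CU$,
\begin{equation}\label{eq: flat}
\partial^{\mathbf{j}}(g_1g_2/X)\ll_{\mathbf{j}}Z^{-20}\qquad\text{for every multi-index }\mathbf{j}\neq\mathbf{0}.
\end{equation}
So we may replace $w(\pm g_1g_2/X)$ by one of its values on each $\mathcal{B}_1\times\mathcal{B}_2$, with total error $O(X^2/Y)$. We also split $\gamma_1$ and $\gamma_2$ into residue classes, so that $\varrho$ is constant. The result is
\begin{equation}\label{eq: separated}
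\Sigma(F)\ll\frac{X^2}{Y}+Y^{O(1)}\Big|\sum_{\gamma_1\in\CA_1}\sum_{\gamma_2\in\CA_2}e(F(\pm\gamma_1\gamma_2))\Big|
\end{equation}
for some sign and some sets $\CA_i\subset\Gamma_{K_iZ}$ with coordinates in cubes $\mathcal{B}_i$. Here $w(\pm g_1g_2/X)$ does not vanish identically on $\mathcal{B}_1\times\mathcal{B}_2$, and the exponent of $Y$ is absolute.

\subsection{Polynomial phases}

\begin{prop}\label{prop: Sigma polynomial}
Let $F\in\mathcal{V}_k$ and $\varepsilon>0$, and let $\eta$ be small enough in terms of $k$ and $\varepsilon$. Then either $\Sigma(F)\ll X^2/Y$, or $\|qF\|_X\leqslant X^{\varepsilon}$ for some integer $1\leqslant q\leqslant X^{\varepsilon}$.
\end{prop}

\begin{proof}
Take $K=\lfloor X^{1/2}\rfloor$ and $X_i=K_iZ$, so that $X\leqslant X_1X_2=XY^{31}$. If the first alternative fails, the double sum in \eqref{eq: separated} is at least $X^2Y^{-O(1)}$ in modulus. Now apply Proposition \ref{prop: bilinear polynomial} with $\varepsilon/2$. Replacing $F(g)$ by $F(-g)$ changes only the signs of the coefficients.
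\end{proof}

\subsection{Logarithmic and monomial phases}

Consider a fixed quadratic form
\begin{equation}\label{eq: Q}
Q(g)=(\mathsf{A}g\mathsf{B})_{12}\,(\mathsf{A}g\mathsf{B})_{21},\qquad\mathsf{A},\mathsf{B}\in\GL_2(\BC),
\end{equation}
with rational coefficients. The subscripts denote matrix entries.

\begin{prop}\label{prop: Sigma smooth}
Let $N=X^2$, and let $f$ be as in \eqref{eq: f}, with the coefficients of $P$ in $[0,1]$. Suppose that $1/2\leqslant Q\leqslant3$ on the support of $w$. If $\eta$ is small enough in terms of $A$ and $\phi$, then $\Sigma(f\circ Q)\ll X^2/Y$.
\end{prop}

\begin{proof}
Put $j_0=\beta+1/2$ if $\phi(x)=x^{\beta}$ with $2\beta$ an odd positive integer, and put $j_0=0$ otherwise. We use \eqref{eq: separated} with
\[
K=\big\lfloor N^{1/(8A(j_0+1))}\big\rfloor,\qquad\kappa=K^{-1/6}.
\]
Thus $K\leqslant X^{1/4}$ and $K^{4j_0}\leqslant N^{1/(2A)}$. Dilate $\mathcal{B}_1$ and $\mathcal{B}_2$ to $\CU$, taking $x_1$ and $\xi_2$ respectively as their first coordinates. We verify the hypotheses of Proposition \ref{prop: bilinear}, with $m=3$, for $\Phi=f(Q(g_1g_2))$.

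\emph{The measures.} By Lemma \ref{lem: count}, a cube of side $\sigma\in[\kappa,1]$ in the dilated coordinates contains
\[
\ll\Big(\frac{\sigma K_i}{W}+1\Big)\Big(\frac{\sigma^2K_iZ}{W^2}+(K_iZ)^{3/5}\Big)\ll\sigma^3K_i^2
\]
points of $\CA_i$. So a fixed multiple of $K_i^{-2}$ times the counting measure on $\CA_i$ is $\kappa$-spaced.

\emph{The derivatives.} By \eqref{eq: flat}, the function $Q(g_1g_2)/N$ stays in $[1/4,4]$ and has bounded derivatives. So every derivative of $\Phi$ is $O(N^A)$. Fix an integer $A_1\geqslant3A$, depending only on $A$ and $\phi$, with $\kappa^{-A_1}\geqslant N^{A+1}$. Fix also an integer $\ell>A$, with $\ell>|\beta|$ in the monomial case. Let $r$ and $\delta$ be given by Proposition \ref{prop: bilinear} for $A_1$ and $\ell$. They do not depend on $\eta$, and condition (1) holds.

\emph{The minor.} Write
\[
\mathsf{A}g_1=\begin{pmatrix}p_1&p_2\\q_1&q_2\end{pmatrix},\qquad g_2\mathsf{B}=\begin{pmatrix}u_1&w_1\\u_2&w_2\end{pmatrix},\qquad\Lambda=\frac{p_1q_1u_2w_2}{N}.
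\]
Here $p_1q_1/c_1^2$ is a fixed polynomial in $\xi_1$, and $u_2w_2/c_2^2$ is a fixed polynomial in $x_2$. By \eqref{eq: product}, if $\xi_1,y_1,y_2,x_2$ are held fixed, then $Q(g_1g_2)/N$ is a real quadratic polynomial in $v=x_1+\xi_2$ with leading coefficient $\Lambda$. Moreover
\[
Q(g_1g_2)/N=\Lambda v^2+O\big(Y^{O(1)}K^{-2}\big).
\]
The left-hand side is at least $1/4$, while $|v|$, $|p_1q_1|/K_1^2$ and $|u_2w_2|/K_2^2$ are at most $Y^{O(1)}$. It follows that $\Lambda>0$ and that
\[
\Lambda=Y^{O(1)},\qquad|p_1q_1|=Y^{O(1)}K_1^2,\qquad|u_2w_2|=Y^{O(1)}K_2^2.
\]
Next,
\[
\frac{Q(g_1g_2)}{N}=\Lambda\Big(\frac{p_2}{p_1}+\frac{w_1}{w_2}\Big)\Big(\frac{q_2}{q_1}+\frac{u_1}{u_2}\Big).
\]
Each bracket is $v$ plus a quantity independent of $x_1$ and $\xi_2$. The difference of the two brackets is
\[
\frac{\det\mathsf{A}}{p_1q_1}+\frac{\det\mathsf{B}}{u_2w_2},
\]
which has modulus $Y^{O(1)}K^{-2}$ because $K_2\geqslant K^3$. Completing the square, we get
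\[
Q(g_1g_2)/N=z^2-\varsigma,\qquad z=\pm\sqrt{\Lambda}\,(v-v_0),\qquad|\varsigma|=Y^{O(1)}K^{-4}.
\]
Here $v_0$ and $\varsigma$ are real and independent of $x_1$ and $\xi_2$. We choose the sign so that $z>0$; then $z\asymp1$.

The polynomial $P(N(z^2-\varsigma))$ has degree less than $2\ell$ in $z$, so it does not affect the minor. In the monomial case, expand
\[
(z^2-\varsigma)^{\beta}=\sum_{j\geqslant0}\binom{\beta}{j}(-\varsigma)^jz^{2\beta-2j}.
\]
None of the binomial coefficients vanishes. The terms with $j<j_0$ are polynomials of degree less than $2\ell$, and $\nu=2\beta-2j_0$ is not a non-negative integer. In the logarithmic case the leading term is $2\log z$, and we put $\nu=0$. In both cases there is a constant $C_{\phi}\neq0$ such that, for each $i\geqslant2\ell$,
\[
\frac{\partial^i}{\partial z^i}\phi(z^2-\varsigma)=C_{\phi}\,\varsigma^{j_0}\Big((-1)^iz^{\nu-i}\int_0^{\infty}u^{i-\nu-1}e^{-u}\nd u+O_i(|\varsigma|)\Big).
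\]
The matrix $\big(\int_0^{\infty}u^{i+j-\nu-1}e^{-u}\nd u\big)_{\ell\leqslant i,j<\ell+r}$ is a Gram matrix of linearly independent functions, so it is non-singular. Differentiation in either first coordinate acts as $\pm W^{-1}\sqrt{\Lambda}\,\partial_z$. The minor in condition (2) therefore has modulus
\[
\gg\big(|T|K^{-4j_0}\big)^rY^{-O_{r,\ell}(1)}\geqslant N^{r/(2A)}Y^{-O_{r,\ell}(1)}.
\]
For $\eta$ small, this exceeds $N^{r/(3A)}\geqslant\kappa^{-r/A_1}$, as required.

Proposition \ref{prop: bilinear} and \eqref{eq: separated} now give
\[
\Sigma(f\circ Q)\ll X^2/Y+Y^{O(1)}X^2\kappa^{\delta},
\]
and the second term is smaller than the first if $\eta$ is small.
\end{proof}

\section{Proof of the main theorems}

For a given value of $|\gamma|\leqslant2X$ there are $O(X)$ matrices $\gamma\in\Gamma$. So the condition $|\gamma|\leqslant X$ may be replaced by a weight satisfying \eqref{eq: weight}, with an error $O(X^2/Y)$. Theorem \ref{thm: SL2} is thus a consequence of Proposition \ref{prop: Sigma polynomial}.

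For Theorems \ref{thm: smooth} and \ref{thm: polynomial}, we reduce the coefficients of $P$ modulo $1$, and in the latter we write $f=P$. Put
\[
X=\sqrt N,\qquad Y=X^{\eta},\qquad R=Y^{1/3}.
\]
We replace the indicator function of $I$ by $V(n/N)$, where $V$ is a trapezoidal function of slope $R$ supported in $[1/2,3]$. Since $|\lambda_i(n)|\leqslant d(n)$, the error is $O(N^{1+o(1)}/R)$. We now express the smoothed sum through the sums $\Sigma(f\circ Q)$.

\subsection{Complex multiplication}

Let $E$ be the imaginary quadratic field. Its class number is odd, so every ideal class is a square. It therefore contains a fractional ideal $\mathfrak{b}=\mathfrak{c}/\bar{\mathfrak{c}}$ of norm $1$, which may be taken prime to the conductors of $\psi_1$ and $\psi_2$. The integral ideals in this class are the $\alpha\mathfrak{b}$ with $\alpha\in\mathfrak{b}^{-1}$. Hence
\[
\lambda_i(n)=\sum_{\alpha\in E,\ |\alpha|^2=n}\epsilon_i(\alpha)\,(\alpha/|\alpha|)^{l_i},
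\]
where $l_i\in\BZ$, and $\epsilon_i$ is supported on a lattice and periodic modulo a sublattice.

Let $\omega_1,\omega_2$ be a basis of $E$ over $\BQ$. For $\alpha,\alpha'\in E$, let $g$ be the matrix of the $\BQ$-linear map $z\mapsto\alpha'z+\alpha\bar z$. This identifies $E^2$ with the rational $2\times2$ matrices, and
\[
\mathsf{A}g\mathsf{A}^{-1}=\begin{pmatrix}\alpha'&\alpha\\\bar\alpha&\bar\alpha'\end{pmatrix},\qquad\mathsf{A}=\begin{pmatrix}\omega_1&\omega_2\\\bar\omega_1&\bar\omega_2\end{pmatrix}.
\]
The equations $|\alpha|^2=n$ and $|\alpha'|^2=n+h$ say that $n$ is the product of the off-diagonal entries above and that $\det g=h$.

The matrices $g$ that occur have bounded denominators, so they lie in finitely many orbits $\Gamma g_0$. On such an orbit, $n=Q(\gamma)$ with $Q$ as in \eqref{eq: Q} and $\mathsf{B}=g_0\mathsf{A}^{-1}$, while $\epsilon_1(\alpha)\epsilon_2(\alpha')$ is a periodic function $\varrho(\gamma)$. The remaining factors are $V(n/N)$ and the two angular characters. We may multiply them by a smooth cutoff to $|\alpha'|\asymp X$ without changing the sum, and their product then has the form $w(\gamma/X)$ with $w$ as in \eqref{eq: weight}. So the smoothed sum consists of $O(1)$ sums $\Sigma(f\circ Q)$.

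\subsection{Eisenstein series}

Here the smoothed sum is
\[
\sum_{\substack{a,b,c,d\geqslant1\\ad-bc=h}}\chi_1(b)\chi_1'(c)\chi_2(a)\chi_2'(d)\,V(bc/N)\,e(f(bc)).
\]
Let $g$ be the matrix with entries $a,b,c,d$. Let $w_0$ equal $1$ on $[0,R]$, vanish beyond $2R$, and be linear in between. We insert $1=w_0(|g|/X)+(1-w_0(|g|/X))$.

In the first part every entry is at least $X/(4R)$. So positivity may be detected by the product of the Lipschitz functions $\min(1,\max(0,4Ru/X))$ over the four entries $u$. The integer matrices of determinant $h$ form finitely many orbits $\Gamma\mathsf{B}$. Thus the first part again consists of $O(1)$ sums $\Sigma(f\circ Q)$, now with $\mathsf{A}=1$.

In the second part some entry exceeds $RX$, so the diagonally opposite entry is $O(X/R)$. One of the other two entries is $O(X)$. Hence one of the products $cd$, $ab$, $ac$, $bd$ is $O(N/R)$. We assign each term to the first product in this list that is so small, and describe the case of $cd$; the others are symmetric.

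For fixed $c$ and $d$, the pairs $(a,b)$ form at most $h$ progressions $(a_0,b_0)+j(c,d)$, along which $n=bc$ moves in steps of $cd$. The other three products and the factor $1-w_0$ are monotone in $j$, and $V$ has bounded variation. Split $j$ into residue classes so that the characters are constant, and sum by parts. The second part is then $O(N^{o(1)}\mathcal{T})$, where
\begin{equation}\label{eq: type I}
\mathcal{T}=\sum_{q\leqslant N^{1-\eta/7}}\ \max_{\mathcal{J}}\Big|\sum_{n\in\mathcal{J}}e(f(n))\Big|,
\end{equation}
and $\mathcal{J}$ runs over the progressions of difference $q$ in $[N/2,3N]$.

\subsection{Conclusion}

Theorem \ref{thm: smooth} follows from Proposition \ref{prop: Sigma smooth} and Lemma \ref{lem: type I}\,(1).

For Theorem \ref{thm: polynomial}, suppose that \eqref{eq: major arc} has no solution. Then $\mathcal{T}$ has a power saving by Lemma \ref{lem: type I}\,(2). It remains to exclude the second alternative of Proposition \ref{prop: Sigma polynomial} for $F=\sum_j\alpha_jQ^j$.

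The form $Q$ does not vanish identically on the singular matrices. So $Q^j$ contains some reduced monomial $\bm_j$ of degree $2j$, and
\[
F_{\bm_j}=\sum_{i\geqslant j}r_{ji}\alpha_i
\]
for fixed rationals $r_{ji}$ with $r_{jj}\neq0$. Suppose that $\|qF\|_X\leqslant X^{\varepsilon}$ with $q\leqslant X^{\varepsilon}$. By descending induction on $j$, a bounded multiple $q'$ of $q$ satisfies $\|q'\alpha_j\|\ll X^{\varepsilon-2j}=N^{\varepsilon/2-j}$ for every $j$. This is a solution of \eqref{eq: major arc}, contrary to our assumption. Theorem \ref{thm: polynomial} follows.

\section{Proof of the bound for $D_h(s)$}

Let $9/10\leqslant\sigma\leqslant1$ and $x=|t|^7$. Partial summation from \eqref{eq: DI} gives
\[
D_h(\sigma+it)=\sum_{n\leqslant x}\frac{d(n)d(n+h)}{n^{\sigma+it}}+O\Big(\frac{x^{1-\sigma}\log^2x}{|t|}+|t|\,x^{7/10-\sigma}\Big),
\]
and the error is $O(1)$. By \eqref{eq: DI} again, the terms with $n\leqslant|t|^{\varepsilon}$ contribute $O(|t|^{\varepsilon(1-\sigma)}\log^3|t|)$.

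Split the remaining terms into dyadic intervals. To each we apply Theorem \ref{thm: smooth} with $\phi=\log$, $T=-t/2\pi$ and $A=\max(8,1/\varepsilon)$; let $\delta_0$ be the resulting exponent. After partial summation, the interval $[N,2N]$ contributes $O(N^{1-\sigma-\delta_0})$. The total is $O(1)$ for $\sigma\geqslant1-\delta_0/2$, and Theorem \ref{thm: zeta} is proved.

\appendix

\section{Classical estimates}

We quote the first lemma from \cite[Proposition 2.1]{SW}.

\begin{lem}\label{lem: integral}
For $\theta\in\mathcal{P}_k$ we have $\big|\int_{\CU}e(\theta(x))\nd x\big|\ll_{m,k}(1+\osc_{\CU}\theta)^{-1/k}$.
\end{lem}

The next lemma combines Proposition 4.3 and Lemma 4.5 of \cite{GT}. Both of its parts are trivial when $H\ll t^{-O(1)}$.

\begin{lem}\label{lem: Weyl}
Let $0<t\leqslant1/2$. All implied constants depend only on $k$.

{\rm(1)} If $|\sum_{1\leqslant j\leqslant H}e(\alpha_1j+\dots+\alpha_kj^k)|\geqslant tH$, then there is an integer $1\leqslant u\ll t^{-O(1)}$ such that $\|u\alpha_i\|\ll t^{-O(1)}H^{-i}$ for $1\leqslant i\leqslant k$.

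{\rm(2)} If $0<\vartheta\leqslant t/4$ and $\|\alpha j^k\|\leqslant\vartheta$ for at least $tH$ integers $1\leqslant j\leqslant H$, then there is an integer $1\leqslant u\ll t^{-O(1)}$ such that $\|u\alpha\|\ll\vartheta\,t^{-O(1)}H^{-k}$.
\end{lem}

The sum \eqref{eq: type I} is now estimated in a standard way.

\begin{lem}\label{lem: type I}
Fix $\eta>0$.

{\rm(1)} If $f$ is as in \eqref{eq: f}, then $\mathcal{T}\ll N^{1-\delta}$ for some $\delta=\delta(A,\eta)>0$.

{\rm(2)} If $f(x)=\alpha_kx^k+\dots+\alpha_1x$, then for some $\delta=\delta(k,\varepsilon,\eta)>0$ and all large $N$, either $\mathcal{T}\leqslant N^{1-\delta}$ or \eqref{eq: major arc} has a solution.
\end{lem}

\begin{proof}
(1) Put $J=N/q\geqslant N^{\eta/7}$. Fix an integer $k>A$, depending only on $A$ and $\eta$, such that $|T|\leqslant J^{k/2}$. Put $H=\lfloor J|T|^{-2/(2k+1)}\rfloor$, and cut $\mathcal{J}$ into pieces of $H$ terms and a shorter remainder.

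On each piece, $f(n_0+qj)$ differs by $O(|T|^{-1/(2k+1)})$ from a polynomial in $j$ of degree $k$. Its leading coefficient $\alpha_k$ satisfies
\[
|\alpha_k|\asymp|T|J^{-k}\leqslant J^{-k/2},\qquad|\alpha_k|H^k\asymp|T|^{1/(2k+1)}.
\]
For small $\delta$, these estimates contradict the conclusion of Lemma \ref{lem: Weyl}\,(1) with $t=N^{-2\delta}$. So the sum over $\mathcal{J}$ is $O(JN^{-2\delta})$, and we sum over $q$.

(2) Suppose that $\mathcal{T}>N^{1-\delta}$, and write $L$ for varying quantities of size $N^{O(\delta)}$. There is $H\leqslant N^{1-\eta/7}$ such that, for at least $H/L$ moduli $q\in[H,2H]$, some progression $n_q+qj$ has a sum of modulus at least $J/L$. Here $J=N/H$.

The coefficient of $j^i$ in $f(n_q+qj)$ is $q^i\sum_{l\geqslant i}\binom{l}{i}\alpha_ln_q^{l-i}$. By Lemma \ref{lem: Weyl}\,(1) and the pigeonhole principle, there is one integer $u\leqslant L$ such that $u$ times this coefficient is within $LJ^{-i}$ of an integer, for all $i\geqslant1$ and for at least $H/L$ of the moduli.

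Assume inductively that $\|u'\alpha_l\|\leqslant LN^{-l}$ for all $l>i$, with $u'\leqslant L$. Then $\|uu'\alpha_iq^i\|\leqslant LJ^{-i}$ for these moduli. Since $J\geqslant N^{\eta/7}$, Lemma \ref{lem: Weyl}\,(2) applies when $\delta$ is small. It gives a multiple $u''\leqslant L$ of $u'$ with $\|u''\alpha_i\|\leqslant LN^{-i}$. After $k$ steps we reach a solution of \eqref{eq: major arc}.
\end{proof}

\end{document}
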